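\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}
\newenvironment{altproof}[1]{\noindent{\em Proof of {#1}}.}{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.5cm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
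\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Self-trapped beams without time averaging]{Self-trapped beams for Maxwell's equations in homogeneous media with instantaneous nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct classical travelling waves of Maxwell's equations in a homogeneous, isotropic and nondispersive medium with the material law
$$D=\big(1+\eps g(|E|^2)\big)E.$$
The waves are periodic in the direction of propagation and decay exponentially in both transverse directions. No time average is taken and no harmonic is neglected. The result holds for an open and dense set of self-focusing laws $g$ and all small $\eps>0$. The profile solves a quasilinear system of mixed type, which we treat by a Nash--Moser scheme.
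\end{abstract}

\maketitle

\section*{Introduction}
\setcounter{section}{1}

Can a beam of light be confined by nothing but the change of refractive index that it creates? We study this question for Maxwell's equations
\begin{equation}\label{eq:maxwell}
\nabla\times E+\partial_tB=0,\qquad \nabla\times H=\partial_tD,\qquad \dive D=\dive B=0
\end{equation}
in the variables $(x,z,t)\in\R^2\times\R\times\R$, with the material law
\begin{equation}\label{eq:law}
B=H,\qquad D=\big(1+\eps g(|E|^2)\big)E.
\end{equation}
The parameter $\eps>0$ measures the nonlinear contribution to the permittivity, which is small in optical materials. Typical laws are the Kerr law $g(s)=s$ and its saturable or cubic--quintic modifications. A {\em self-trapped beam} is a nontrivial classical solution that depends only on $x$ and on a phase $kz-\omega t$, is periodic in the phase, and tends to zero as $|x|\to\infty$.

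Chiao, Garmire and Townes \cite{CGT} predicted such beams from the paraxial equation
\begin{equation}\label{eq:nls}
-\Delta Q+\lambda Q=g(Q^2)Q\quad\text{in }\R^2,
\end{equation}
whose derivation discards the vector character of the field and the higher harmonics. The mathematical theory has restored the first of these, but it avoids the second by replacing $|E|^2$ in \eqref{eq:law} with its time average. A field of the form $U(x)\cos(kz-\omega t)+\wt U(x)\sin(kz-\omega t)$ then leads to a stationary variational problem. In this averaged model, transverse electric modes were found by Stuart \cite{Stuart} and by McLeod, Stuart and Troy \cite{MST}. Transverse magnetic modes were found by Stuart and Zhou \cite{SZ} for saturable laws, and by Mederski and Schino \cite{MS} for a class containing the Kerr law. Mederski and Reichel \cite{MR} treated media without cylindrical symmetry.

Much less is known for the instantaneous law. The system is then quasilinear, every harmonic travels at the speed of the fundamental one, and linearly polarized plane waves typically break in finite time, cf. \cite{KM}. The exact travelling waves in the literature rely on a waveguide. The coefficients contain Dirac measures in \cite{BIR,KR}, while Ohrem and Reichel \cite{OR1} obtain weak solutions when a defocusing nonlinearity is confined to a core. Waveguides with retarded laws are studied in \cite{Ohrem,OR2}. We know of no earlier construction of a self-trapped beam for \eqref{eq:maxwell}--\eqref{eq:law}, for any self-focusing $g$.

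Let $\cG$ be the set of laws satisfying
\begin{itemize}
\item[(G)] $g\in\cC^\infty([0,\infty))$, $g(0)=0$ and $g'(0)>0$,
\end{itemize}
with the topology of locally uniform convergence of all derivatives. We write $\T:=\R/2\pi\Z$.

\begin{Th}\label{th:main}
There is an open and dense set $\cG_0\subset\cG$ such that for each $g\in\cG_0$ one can find $\lambda_0>0$ and a positive radial solution $Q$ to \eqref{eq:nls} at $\lambda=\lambda_0$ with the following property. Given an integer $l\ge4$, for all sufficiently small $\eps>0$ and every $k>0$, system \eqref{eq:maxwell}--\eqref{eq:law} has a self-trapped beam
$$(E,B)(x,z,t)=(E_\eps,B_\eps)\big(k\sqrt\eps\,x,\,kz-\omega t\big),\qquad \omega=k\sqrt{1-\eps\lambda_\eps}.$$
The profiles $E_\eps,B_\eps\in H^l(\R^2\times\T)^3$, as functions of $(y,\theta)$, decay exponentially as $|y|\to\infty$. As $\eps\to0$, we have $\lambda_\eps\to\lambda_0$ and
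$$E_\eps(y,\theta)\to Q(|y|)(\cos\theta,\sin\theta,0)\quad\text{in }H^l(\R^2\times\T)^3.$$
\end{Th}

In particular, these beams are of class $\cC^{l-2}$ for all time and have finite electromagnetic energy per unit length in $z$. The set $\cG_0$ is defined by conditions (Q1)--(Q6) in Section \ref{sec:profiles}, which involve only ordinary differential operators. It does not contain the exactly cubic law $g(s)=s$, which remains open, see Remark \ref{rem:kerr}. However, an arbitrarily small correction of that law suffices.

\begin{Cor}\label{cor:kerr}
For every $\eta>0$ there is $f\in\cC^\infty([0,\infty))$, with $|f'-1|\le\eta$ everywhere and $f(s)=s$ outside a compact subset of $(0,\eta)$, such that \eqref{eq:maxwell} with $B=H$ and $D=(1+f(|E|^2))E$ has a self-trapped beam.
\end{Cor}

Let us describe the proof. A circularly polarized paraxial beam has constant intensity in time and generates no harmonics. The exact beam does generate them, and they carry angular momentum, cf. \cite{KF}. We therefore look for fields invariant under screw motions about the $z$-axis, which reduces the problem to a system in the plane. For a radial solution $Q=Q(r)$ to \eqref{eq:nls}, set
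\begin{equation}\label{eq:potentials}
\beta:=Q^2g'(Q^2),\qquad V_-:=\lambda-g(Q^2),\qquad V_+:=V_--2\beta,\qquad W:=-V_+-r^{-2}.
\end{equation}
For our profiles, the reduced system is elliptic where $W<0$ and has real characteristics where $W>0$. The latter region cannot be empty, because differentiation of \eqref{eq:nls} gives
\begin{equation}\label{eq:zeromode}
\Delta Q'+WQ'=0.
\end{equation}
It is an annulus $r_1<r<r_2$, in which the characteristics bounce between two sonic circles with rotation number
\begin{equation}\label{eq:alpha}
\alpha:=\frac1\pi\int_{r_1}^{r_2}\sqrt W\,dr.
\end{equation}
These trapped rays produce small divisors. We keep $\alpha$ equal to a suitable quadratic irrational by adjusting the speed of the beam. A Bohr--Sommerfeld rule then shows that the linearized operator at the paraxial profile has an inverse that is bounded in every Sobolev norm, although it gains no derivatives. Together with the solution we construct a diffeomorphism that straightens the characteristics, after which the relevant perturbation has order zero.

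Several of the tools are borrowed. Straightening of characteristics within a Nash--Moser scheme comes from the theory of water waves \cite{IP,PT}, and badly approximable frequencies are used for semilinear wave equations in \cite{Bambusi}. We also use Zehnder's approximate inverses \cite{Zehnder} and Alinhac's good unknown \cite{Alinhac}.

Section \ref{sec:setting} reduces Maxwell's equations to the plane. In Section \ref{sec:profiles} we define $\cG_0$, prove that it is open and dense, and invert the unperturbed operator. Section \ref{sec:linear} deals with the perturbed operator, and Section \ref{sec:beams} contains the iteration.

\section{Functional setting}\label{sec:setting}

The system is invariant under dilations of $(x,z,t)$, so we take $k=1$. For $\lambda>0$ put
$$\delta:=\sqrt\eps,\qquad c:=\sqrt{1-\eps\lambda},\qquad y:=\delta x,\qquad \theta:=z-ct.$$
We use potentials $U=(A,\vp)\colon\R^2\times\T\to\R^3\times\R$, with $B=\nabla\times A$ and $E=-\partial_tA-\nabla\vp$. In the new variables,
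$$E=\cE U:=c\,\partial_\theta A-(\delta\nabla_y\vp,\partial_\theta\vp),\qquad \partial_t^2-\Delta_{x,z}=\eps\Lambda,\qquad \Lambda:=-\Delta_y-\lambda\partial_\theta^2.$$
Let $\cE^*$ be the formal adjoint of $\cE$, let $\Sigma:=\diag(1,1,1,-1)$, and consider
\begin{equation}\label{eq:main}
F(U,\lambda):=\Sigma\Lambda U-\cE^*\big(g(|\cE U|^2)\cE U\big)=0.
\end{equation}
This equation depends smoothly on $\delta$, including at $\delta=0$.

\begin{Lem}\label{lem:maxwell}
Let $\eps>0$ and let $U\in H^5(\R^2\times\T)^4$ solve \eqref{eq:main}, with $U(y,\theta+\pi)=-U(y,\theta)$. Then $E$ and $B$ solve \eqref{eq:maxwell}--\eqref{eq:law} and decay exponentially in $|y|$.
\end{Lem}
\begin{proof}
With $P_{\rm nl}:=\eps g(|E|^2)E$, equation \eqref{eq:main} reads
$$(\partial_t^2-\Delta)A=\partial_tP_{\rm nl},\qquad(\partial_t^2-\Delta)\vp=-\dive P_{\rm nl}.$$
Hence $\Lambda(\partial_t\vp+\dive A)=0$. On $\pi$-antiperiodic functions we have $\Lambda\ge\lambda$, so $\partial_t\vp+\dive A=0$. In this gauge the two wave equations are $\nabla\times B=\partial_tD$ and $\dive D=0$. The other two Maxwell equations hold by the definition of $E$ and $B$.

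Now test \eqref{eq:main} with $e^{2\sigma\min\{|y|,R\}}\Sigma U$. We have $\int_\T|U|^2\le\int_\T|\partial_\theta U|^2$, and $g(|E|^2)\to0$ as $|y|\to\infty$. For small $\sigma>0$ this bounds $e^{\sigma\min\{|y|,R\}}\nabla_{y,\theta}U$ in $L^2$, independently of $R$. Interpolation with the $\cC^2$-bound for $U$ on unit balls gives pointwise decay.
\end{proof}

Let $R_\theta$ denote the rotation by $\theta$ of the first two coordinates in $\R^2$, $\R^3$ or $\R^4$, and let $J:=\partial_\theta R_\theta|_{\theta=0}$. We look for {\em helical} solutions
\begin{equation}\label{eq:helical}
U(y,\theta)=R_\theta\,u(R_{-\theta}y),\qquad u\colon\R^2\to\R^4.
\end{equation}
In what follows $x$ denotes the argument of $u$, and $(r,\phi)$ are its polar coordinates. Since $F$ commutes with screw motions, \eqref{eq:main} is equivalent to the equation for $u$ obtained by replacing $\partial_\theta$ with
$$\cD:=J-\partial_\phi\qquad(\cD=-\partial_\phi\text{ on the last two components}).$$
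We keep the letters $F,\Lambda,\cE$ for the reduced operators. We call $u$ {\em symmetric} if
\begin{equation}\label{eq:symm}
u(-x)=\diag(1,1,-1,-1)u(x),\qquad u(x_1,-x_2)=\diag(-1,1,1,1)u(x).
\end{equation}
The operator $F$ commutes with both involutions. The first condition says that $U$ is $\pi$-antiperiodic, and the second removes the translations in $z$. We denote by $\Gamma$ the group of the matrices $\diag(\pm1,\pm1)$ acting on $x$.

For an integer $s\ge0$, let $\cH^s$ be the space of functions on $\R^2$ with finite norm
$$\|f\|_s:=\|f(R_{-\theta}y)\|_{H^s(\R^2\times\T)}.$$
This norm is equivalent to $\sum_{|\nu|+j\le s}\|\partial^\nu\partial_\phi^jf\|_{L^2}$, and to the $H^s(\R^2)$-norm on functions supported in a fixed compact set. The spaces $\cH^s$ inherit from $\R^2\times\T$ the embedding $\cH^{s+2}\subset\cC^s$, the interpolation inequalities, and Moser's tame estimates for products and smooth functions, see \cite[Part II]{Hamilton}. Radial Fourier cutoffs on $\R^2\times\T$ give smoothing operators $\Pi_N$ that respect $\Gamma$ and satisfy
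\begin{equation}\label{eq:smoothing}
\|\Pi_Nf\|_{s+j}\lesssim N^j\|f\|_s,\qquad \|f-\Pi_Nf\|_s\lesssim N^{-j}\|f\|_{s+j}.
\end{equation}
The symbol $\lesssim$ hides constants independent of $N$, of $\delta$ and of the functions being estimated.

The linearization of $F$ at $u$ is the symmetric operator $\Sigma\Lambda-\cE^*P\cE$, where
$$P:=g(|E|^2)I+2g'(|E|^2)EE^T,\qquad E=\cE u.$$
Write covectors as $\xi=\rho\,dr+\zeta\,d\phi$, so that $\zeta=x_1\xi_2-x_2\xi_1$. Set $\kappa:=(-\delta\xi,\zeta)\in\R^3$ and
\begin{gather*}
q:=|\xi|^2+\lambda\zeta^2,\qquad p_o:=q-c^2g\,\zeta^2,\qquad
p_e:=p_o-2g'\Big(c^2\zeta^2|E|^2-\frac{\langle\kappa,E\rangle^2}{1+\eps g}\Big),
\end{gather*}
where $g$ and $g'$ are evaluated at $|E|^2$. These are quadratic forms in $\xi$. The last two describe the ordinary and the extraordinary waves.

\begin{Lem}\label{lem:det}
The principal symbol of $\Sigma\Lambda-\cE^*P\cE$ has determinant $-(1+\eps g)\,q^2p_op_e$.
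\end{Lem}
\begin{proof}
The symbol is $q\Sigma-\tau^TP\tau$, with the $3\times4$ matrix $\tau=(c\zeta I,-\kappa)$. Its determinant equals $-q\det(qI-CP)$, where $C:=\tau\Sigma\tau^T=c^2\zeta^2I-\kappa\kappa^T$. Since $c^2=1-\eps\lambda$, the matrix $qI-gC=p_oI+g\kappa\kappa^T$ has the eigenvalues $p_o$, $p_o$ and $(1+\eps g)q$. For $p_o\ne0$,
$$(qI-gC)^{-1}C=p_o^{-1}\big(c^2\zeta^2I-(1+\eps g)^{-1}\kappa\kappa^T\big).$$
The rank-one term in $P$ therefore multiplies the determinant by $p_e/p_o$. The case $p_o=0$ follows by continuity.
\end{proof}

If $\delta=0$ and $Q$ is a radial solution to \eqref{eq:nls}, then $\bar u:=(0,-Q,0,0)$ is a symmetric solution to \eqref{eq:main}. Here $\cE\bar u=(Q,0,0)$ and $P=\diag(g+2\beta,g,g)$. Let $L_0$ be the linearization at $\bar u$. Its principal symbol is block diagonal:
\begin{equation}\label{eq:ell0}
\ell_0=\diag(p_0,\ell_0'),\qquad p_0:=\rho^2-W\zeta^2,\qquad \det\ell_0'=-q^2\big(\rho^2+(V_-+r^{-2})\zeta^2\big).
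\end{equation}
At this solution $p_e=p_0$.

\section{Analysis of the paraxial profiles}\label{sec:profiles}

Let $g\in\cG$ and $\lambda>0$, and let $Q\in H^2(\R^2)$ be a radial solution to \eqref{eq:nls}. Then $Q$ is smooth and decays exponentially with all its derivatives. Consider the following conditions.
\begin{itemize}
\item[(Q1)] $Q>0$, $Q''(0)<0$, $Q'<0$ for $r>0$, and $-\Delta+V_+$ is invertible on radial functions.
\item[(Q2)] $V_-+r^{-2}>0$ for all $r>0$.
\item[(Q3)] $W$ has exactly two zeros $r_1<r_2$, and both are simple.
\end{itemize}
By (Q1) and the implicit function theorem, $Q$ has a locally unique continuation to nearby $(g,\lambda)$. It depends continuously on $(g,\lambda)$ in every Sobolev norm, and smoothly on finitely many parameters. Conditions (Q1)--(Q3) persist. On bounded sets this follows from $\cC^2$-closeness, and for large $r$ it follows from $V_\pm>0$ and the maximum principle. Thus \eqref{eq:alpha} defines a function $\alpha(g,\lambda)$, whose variations are
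\begin{equation}\label{eq:dalpha}
\dot\alpha=\frac1{2\pi}\int_{r_1}^{r_2}\dot W\,W^{-1/2}\,dr.
\end{equation}
On $[r_1,r_2]$ we have $2\beta=W+V_-+r^{-2}>0$. We put
\begin{gather*}
W_2:=V_+-\frac{2V_+V_-}{\beta}-\frac1{4r^2},\\
\gamma:=\frac1{24\pi}\frac{d}{d\mu}\Big|_{\mu=0}\int_{\{W>-\mu\}}\frac{W''}{\sqrt{\mu+W}}\,dr-\frac1{2\pi}\int_{r_1}^{r_2}\frac{W_2}{\sqrt W}\,dr.
\end{gather*}
All we need about $\gamma$ is that it is continuous in $(g,\lambda)$, which holds because the zeros of $W$ are simple. Finally, for $n=2,4,\dots$ and $\Delta_n:=\partial_r^2+r^{-1}\partial_r-n^2r^{-2}$, define the self-adjoint operator
$$M_n:=-\begin{pmatrix}(n-1)^{-2}&0\\0&(n+1)^{-2}\end{pmatrix}\Delta_n+V_-I-\beta\begin{pmatrix}1&1\\1&1\end{pmatrix}\quad\text{in }L^2(r\,dr)^2.$$
Its essential spectrum is $[\lambda,\infty)$, so it is invertible whenever it is injective. The remaining conditions are as follows.
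\begin{itemize}
\item[(Q4)] $\partial_\lambda\alpha\ne0$.
\item[(Q5)] $\alpha$ is a root of a quadratic polynomial with integer coefficients and discriminant $\fd\in\{5,8\}$, and $4\gamma\sqrt{\fd}\notin\Z\setminus\{0\}$.
\item[(Q6)] $M_n$ is injective for all $n=2,4,\dots$
\end{itemize}
We define $\cG_0$ as the set of $g\in\cG$ for which some $(\lambda,Q)$ satisfies (Q1)--(Q6).

\begin{Lem}\label{lem:townes}
For $g(s)=s$ and $\lambda=1$, the positive radial solution to \eqref{eq:nls} satisfies {\rm(Q1)--(Q3)}.
\end{Lem}
\begin{proof}
Condition (Q1) is classical, see \cite{Kwong} and \cite[Lemma 2.1]{CGNT}. Put $\sigma:=-rQ'/Q$ and $\nu:=r^2(Q^2-1)$, and let a dot stand for $r\,d/dr$ in this proof. Then
$$\dot\sigma=\sigma^2+\nu,\qquad \dot\nu=2\nu-2\sigma(\nu+r^2).$$
As in \cite{Kwong}, $\sigma$ is increasing. Indeed, $\dot\sigma>0$ near $r=0$, and at any zero of $\dot\sigma$ we have $\ddot\sigma=-2\sigma^2-2\sigma r^2Q^2<0$. Such a zero would force $\sigma$ to be bounded, contrary to the exponential decay of $Q$.

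Next,
$$(\nu+\sigma^2-2\sigma)^{\textstyle\cdot}=2\sigma(\sigma^2-\sigma-r^2).$$
As long as $\sigma\le1$ the right-hand side is negative, so $\nu<2\sigma-\sigma^2\le1$. Once $\sigma\ge1$, we have $\dot\nu\le-2r^2$. Hence $\nu<1$ everywhere, which is (Q2).

Finally, $r^2W=r^2(3Q^2-1)-1$ and $(r^2W)^{\textstyle\cdot}=2r^2\big(3Q^2(1-\sigma)-1\big)$. The last factor is positive at $r=0$, decreases strictly while $\sigma<1$, and is negative afterwards. So $r^2W$ rises from $-1$ and then falls to $-\infty$, with only one critical point in $(0,\infty)$. Its maximum is positive, since \eqref{eq:zeromode} gives $\int W(Q')^2r\,dr=\int(Q'')^2r\,dr$. This proves (Q3).
\end{proof}

We recall the Bohr--Sommerfeld rule to second order \cite{CdV,HR,ILR}. Let $V_0,V_2\in\cC^\infty(\R)$ be constant near $\pm\infty$. Suppose that $\{V_0\le0\}$ is a compact interval and that $V_0'\ne0$ at its endpoints. Then every eigenvalue $\mu$ of $-\hbar^2\partial_r^2+V_0+\hbar^2V_2$ in a fixed small neighbourhood of $0$ satisfies, for some $j\in\Z$,
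\begin{equation}\label{eq:BS}
\int\sqrt{\mu-V_0}\,dr-\frac{\hbar^2}2\int\frac{V_2\,dr}{\sqrt{\mu-V_0}}-\frac{\hbar^2}{24}\frac d{d\mu}\int\frac{V_0''\,dr}{\sqrt{\mu-V_0}}=\pi\hbar\Big(j+\frac12\Big)+O(\hbar^3).
\end{equation}
The integrals are taken over $\{V_0<\mu\}$. The remainder is uniform when $V_0$ and $V_2$ range over a $\cC^\infty$-compact family of such potentials.

\begin{Lem}\label{lem:high}
Suppose that {\rm(Q1)--(Q3)} and {\rm(Q5)} hold at $(g_0,\lambda_0)$. There are $C$ and $n_0$ such that $\|M_n^{-1}\|\le Cn^2$ for all even $n\ge n_0$ and all $(g,\lambda)$ near $(g_0,\lambda_0)$ with $\alpha(g,\lambda)=\alpha(g_0,\lambda_0)$.
\end{Lem}
\begin{proof}
Suppose not. Then there are a sequence of such parameters converging to $(g_0,\lambda_0)$, integers $n\to\infty$, and unit vectors $(b_+,b_-)$ with $M_n(b_+,b_-)=o(\hbar^2)$, where $\hbar:=1/n$. All error terms below are measured in $L^2(r\,dr)$. Put $K:=-\hbar^2\Delta_n$ and $f_\pm:=b_+\pm b_-$. Multiplying the two equations by $(1\mp\hbar)^2$ and taking their sum and difference, we get
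\begin{equation}\label{eq:fpm}
\begin{aligned}
\big(K+(1+\hbar^2)V_+\big)f_+&=2\hbar V_-f_-+o(\hbar^2),\\
\big(K+(1+\hbar^2)V_-\big)f_-&=2\hbar V_+f_++o(\hbar^2).
\end{aligned}
\end{equation}
By (Q2), $K+V_-$ is bounded below by a positive constant. Hence $f_-=O(\hbar)$, $\|f_+\|\to\sqrt2$, $(K+V_+)f_+=O(\hbar^2)$ and $\hbar f_+'=O(1)$.

Let $\vartheta$ be smooth, constant near $0$ and near $\infty$, and zero near $[r_1,r_2]$. Then
$$\|\hbar(\vartheta f_+)'\|^2-\langle W\vartheta f_+,\vartheta f_+\rangle=\langle(K+V_+)f_+,\vartheta^2f_+\rangle+\hbar^2\|\vartheta'f_+\|^2,$$
and $-W$ has a positive lower bound on $\supp\vartheta$. Using this identity twice, with nested cutoffs, we obtain
\begin{equation}\label{eq:agmon}
\|\vartheta f_+\|+\|\hbar(\vartheta f_+)'\|=O(\hbar^2).
\end{equation}

Choose $\chi\in\cC_0^\infty(0,\infty)$, supported in $\{\beta>0\}$ and equal to $1$ near $[r_1,r_2]$, and put $a:=\chi V_+/\beta$. Since $V_--V_+=2\beta$, we have
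$$(K+V_-)(af_+)=2\beta af_++O(\hbar)=2V_+f_++O(\hbar).$$
The second equation in \eqref{eq:fpm} thus gives $f_-=\hbar af_++O(\hbar^2)$. We insert this into the first one and use \eqref{eq:agmon}. It follows that $\psi:=\sqrt r\chi f_+$ has norm bounded away from zero in $L^2(dr)$ and satisfies
$$(-\hbar^2\partial_r^2-W+\hbar^2W_2)\psi=o(\hbar^2).$$
Modify the potentials outside $\supp\chi$, without creating another well, so that \eqref{eq:BS} applies. The resulting operator has an eigenvalue $\mu=o(\hbar^2)$. Therefore $\alpha+\gamma\hbar^2=\hbar(j+\frac12)+o(\hbar^2)$ for some integers $j$. With $p:=2j+1$ and $p':=2n$, this means that $p'(p-p'\alpha)\to4\gamma$.

Let $a_0\alpha^2+a_1\alpha+a_2=0$ be the equation in (Q5), and let $\alpha^*$ be its other root. The nonzero integers
$$a_0p^2+a_1pp'+a_2p'^2=p'(p-p'\alpha)\,a_0(p/p'-\alpha^*)$$
converge to $\pm4\gamma\sqrt\fd$. This contradicts (Q5).
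\end{proof}

To perturb $g$, we prescribe the perturbation of $Q$. Assume (Q1)--(Q3). For small $\psi\in\cC_0^\infty(0,\infty)$, the function $Q_\psi:=Q+\psi$ is still decreasing, and
$$g_\psi(Q_\psi^2):=\lambda-\Delta Q_\psi/Q_\psi$$
defines a law with $g_\psi-g\in\cC_0^\infty(0,Q(0)^2)$. The profile for $(g_\psi,\lambda)$ is $Q_\psi$. By \eqref{eq:nls} and \eqref{eq:zeromode}, the derivatives at $\psi=0$ in the direction $\psi$ are
\begin{equation}\label{eq:dV}
\dot V_-=\frac{(\Delta-V_-)\psi}{Q},\qquad \dot V_+=-\dot W=\frac{(\Delta+W)\psi'}{Q'}.
\end{equation}

\begin{Lem}\label{lem:independent}
Under {\rm(Q1)--(Q3)}, the functional $\psi\mapsto\dot\alpha$ is not zero. If $0\ne b\in\ker M_n$, then there is $\psi$ with $\dot\alpha=0$ and $\langle\dot M_nb,b\rangle\ne0$.
\end{Lem}
\begin{proof}
By \eqref{eq:dalpha} and \eqref{eq:dV}, the distribution $\psi\mapsto\dot\alpha$ on $(0,\infty)$ is obtained by applying to $\mathbf 1_{(r_1,r_2)}W^{-1/2}$ a third-order differential operator whose leading coefficient does not vanish. It is therefore not a smooth function, and in particular it is not zero.

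Write $b=(b_+,b_-)$ and $f_\pm=b_+\pm b_-$. Then
$$2\langle\dot M_nb,b\rangle=\int_0^\infty(\dot V_+f_+^2+\dot V_-f_-^2)\,r\,dr=\int_0^\infty\Theta\,\psi\,dr,$$
with the smooth density
$$\Theta:=-\Big(r(\Delta+W)\frac{f_+^2}{Q'}\Big)'+r(\Delta-V_-)\frac{f_-^2}{Q}.$$
It suffices to show that $\Theta\not\equiv0$, for then the two functionals are linearly independent.

The functions $b_\pm e^{in\phi}$ solve an elliptic system on $\R^2$ and are smooth. Hence $r^{-n}f_\pm$ are smooth even functions of $r$. Their values $c_\pm$ at $r=0$ do not both vanish, by uniqueness for the regular singular initial value problem. Recall that $W+r^{-2}$ is smooth and even. If $c_+\ne0$, then
$$\Theta=-\frac{8n(n-1)^2c_+^2}{Q''(0)}\,r^{2n-3}+O(r^{2n-1}).$$
If $c_+=0$, then $\Theta=4n^2c_-^2Q(0)^{-1}r^{2n-1}+O(r^{2n+1})$. In both cases $\Theta\not\equiv0$.
\end{proof}

\begin{Th}\label{th:generic}
The set $\cG_0$ is open in $\cG$. Every $g\in\cG$ can be moved into $\cG_0$ by a perturbation in $\cC_0^\infty(0,\infty)$ that is arbitrarily small in any given $\cC^j$-norm.
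\end{Th}
\begin{proof}
Let (Q1)--(Q6) hold at $(g_0,\lambda_0)$. By (Q4), for $g$ near $g_0$ there is $\lambda$ near $\lambda_0$ with the same value of $\alpha$. Conditions (Q1)--(Q5) persist. Lemma \ref{lem:high} gives (Q6) for $n\ge n_0$, and the finitely many other operators $M_n$ remain invertible. So $\cG_0$ is open.

Now let $g\in\cG$. The substitution $Q(r)=(\lambda/g'(0))^{1/2}\wt Q(\sqrt\lambda r)$ transforms $(g,\lambda)$ into the pair $(\lambda^{-1}g(\lambda\,\cdot/g'(0)),1)$. It preserves (Q1)--(Q3) and $\alpha$. As $\lambda\to0$, the transformed law converges to the Kerr law. By Lemma \ref{lem:townes}, there is $\lambda_*>0$ such that $g$ and all nearby laws have a branch of profiles satisfying (Q1)--(Q3) for $0<\lambda\le\lambda_*$. Along each branch, $\alpha$ tends to the value $\alpha_K$ of the Kerr law as $\lambda\to0$.

By Lemma \ref{lem:independent}, after a small perturbation we may assume that $\alpha(g,\lambda_*)\ne\alpha_K$. Then (Q4) holds at some $\lambda_1<\lambda_*$. Since $\sqrt{8/5}$ is irrational, one of the numbers $\fd=5,8$ satisfies $4\gamma\sqrt\fd\notin\Z\setminus\{0\}$ at $\lambda_1$, and hence near $\lambda_1$. The roots of integer quadratics of discriminant $\fd$ are dense in $\R$. Indeed, they include all numbers whose continued fraction ends with $1,1,\dots$ if $\fd=5$, and with $2,2,\dots$ if $\fd=8$. So (Q1)--(Q5) hold at some $\lambda_0$ near $\lambda_1$.

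It remains to remove the kernels of the operators $M_n$ with $n<n_0$, where $n_0$ is given by Lemma \ref{lem:high}, while keeping $\alpha$ fixed. Let $0\ne b\in\ker M_n$. Lemma \ref{lem:independent} and the implicit function theorem, applied in a two-dimensional space of functions $\psi$, give a curve of laws $g_\tau$ along which $\alpha(g_\tau,\lambda_0)$ is constant and $\langle\dot M_nb,b\rangle\ne0$ at $\tau=0$. The Lyapunov--Schmidt reduction of the perturbed operator to $\ker M_n$ is $\tau$ times the compression of $\dot M_n$, up to $o(\tau)$. It is nonzero for small $\tau\ne0$, so the dimension of the kernel drops. The other kernels do not grow. After finitely many small steps, (Q6) holds.
\end{proof}

From now on we fix $g\in\cG_0$ and $(\lambda_0,Q)$ satisfying (Q1)--(Q6). The objects $\bar u$, $L_0$, $W$ and $\alpha$ refer to this choice. Let
$$\cA:=\{r_1\le|x|\le r_2\}.$$
Choose radial cutoffs $\chi_0,\chi_1\in\cC_0^\infty(\R^2\setminus\{0\})$, with $\chi_0=1$ near $\cA$ and $\chi_1=1$ near $\supp\chi_0$.

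\begin{Lem}\label{lem:L0}
For every symmetric $f\in\cH^s$, the equation $L_0h=f$ has a unique symmetric solution $h=L_0^{-1}f\in L^2$, and
$$\|h\|_s+\|(1-\chi_0)h\|_{s+2}\lesssim\|f\|_s.$$
\end{Lem}
\begin{proof}
The last two equations decouple from the first two and are equivalent to
$$\Lambda(h_3-h_4)=f_3+f_4,\qquad \Lambda h_3=f_3-\cD\big(g(Q^2)\cD(h_3-h_4)\big).$$
On odd scalar functions, $\Lambda\colon\cH^{s+2}\to\cH^s$ is an isomorphism. This determines $h_3$ and $h_4$.

Write $a:=h_1+ih_2=\sum a_n(r)e^{in\phi}$ and $\hat f:=f_1+if_2=\sum\hat f_n(r)e^{in\phi}$. By \eqref{eq:symm}, only even $n$ occur and the coefficients are purely imaginary. The first two equations read
\begin{equation}\label{eq:transverse}
-\Delta a-\lambda_0\cD^2a+\cD\big(g(Q^2)\cD a+2\beta\,\mathrm{Re}\,\cD a\big)=\hat f,\qquad\cD=i-\partial_\phi.
\end{equation}
In terms of the real functions $b_n:=i(1-n)a_n$, this becomes
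$$(-\Delta+V_+)b_0=i\hat f_0,\qquad M_n(b_n,b_{-n})=\Big(\frac{i\hat f_n}{1-n},\frac{i\hat f_{-n}}{1+n}\Big),\quad n=2,4,\dots$$
By (Q1), (Q6) and Lemma \ref{lem:high}, there is a unique solution, and $\|a\|_0\lesssim\|f\|_0$.

Let $\Omega$ be the operator that multiplies the $n$-th angular mode by $1+|n|$. It commutes with $L_0$ and preserves symmetry. Elliptic regularity for $\Delta$ in \eqref{eq:transverse} gives $\|a\|_s\lesssim\|f\|_{s-2}+\|\Omega^2a\|_{s-2}$. For even $s$, iteration yields $\|a\|_s\lesssim\|f\|_{s-2}+\|\Omega^sa\|_0\lesssim\|f\|_s$. Odd $s$ follow by interpolation.

By \eqref{eq:ell0}, (Q2) and (Q3), $L_0$ is elliptic in $\R^2\setminus\cA$. Since $P\to0$ at infinity, the corresponding operator on $\R^2\times\T$ is uniformly elliptic for large $|y|$. Interior estimates in these two regions give the bound for $(1-\chi_0)h$.
\end{proof}

\section{The linearized problem}\label{sec:linear}

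Our unknown is $w=(v,X,\lambda)$. Here $v\in\bigcap_s\cH^s$ is symmetric, and $X$ is a smooth $\Gamma$-equivariant vector field supported in $\supp\chi_1$. We set
$$\Phi:=\mathrm{id}+X,\qquad u:=(\bar u+v)\circ\Phi^{-1},\qquad [w]_s:=\delta+\|v\|_s+\|X\|_s+|\lambda-\lambda_0|.$$
For an increment $\dot w=(\dot v,\dot X,\dot\lambda)$ we write $\|\dot w\|_s:=\|\dot v\|_s+\|\dot X\|_s+|\dot\lambda|$. We call $\bar w:=(0,0,\lambda_0)$, with $\delta=0$, the {\em base point}.

The letter $m$ denotes a number of lost derivatives. It will be increased finitely many times, and it never depends on the indices $s$ and $S$ below. We always assume that $[w]_m$ is small. This smallness and the implicit constants may depend on $S$, and the constants may also depend on $s$.

Pulling back by $\Phi$, we define
$$\cF(w):=\det(D\Phi)\,F(u,\lambda)\circ\Phi,\qquad \pi(w)(x,\xi):=p_e\big(\Phi(x),D\Phi(x)^{-T}\xi\big),$$
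where $p_e$ is computed from $(u,\lambda)$. On $\supp\chi_1$, we divide the quadratic form $\pi(w)$ by its coefficient of $\rho^2$, which is close to $1$, and write the result as
$$p_0+e(w),\qquad e(w)=e_1(x)\rho\zeta+e_2(x)\zeta^2.$$
The form $e(w)$ is $\Gamma$-invariant. We shall solve
$$\cR(w):=\big(\cF(w),\,e(w)|_\cA\big)=0,$$
and we measure the residual by $\|\cR\|_s:=\|\cF\|_s+\|e\|_{\cC^s(\cA)}$. The second equation says that $\Phi$ maps the unperturbed characteristics in $\cA$ to the perturbed ones.

By the chain rule, $\cF$ and $e$ are smooth functions of $\delta$, $\lambda$, $x$ and of the derivatives of $\bar u+v$ and $X$ up to order two. Outside $\supp\chi_1$, the variable $x$ enters $\cF$ only through the vector field $\partial_\phi$. Both $\cF$ and $e$ vanish at the base point. Moser's estimates and Taylor's formula therefore give, for small $[w]_m$ and $\|\dot w\|_m$,
\begin{equation}\label{eq:taylor}
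\begin{gathered}
\|\cR(w)\|_s\lesssim[w]_{s+m},\qquad \|\cR'(w)\dot w\|_0\lesssim\|\dot w\|_m,\\
\|\cR(w+\dot w)-\cR(w)-\cR'(w)\dot w\|_0\lesssim\|\dot w\|_m^2.
\end{gathered}
\end{equation}

We extend functions from $\cA$ by Seeley's operator in the variable $r$ \cite{Seeley}. It is linear, bounded in every $\cC^s$, and commutes with $\Gamma$. We arrange that all extensions are supported in $\{\chi_0=1\}$.

We begin with the equation for $X$. Our Poisson bracket is $\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$. For $Y=a\partial_r+b\partial_\phi$, subtracting from $\{Y\cdot\xi,p_0\}$ the multiple of $p_0$ that removes the term in $\rho^2$ gives
$$\cK Y:=2(W\partial_\phi a-\partial_rb)\rho\zeta+(2W\partial_\phi b-2W\partial_ra-W'a)\zeta^2.$$
For $e=e_1\rho\zeta+e_2\zeta^2$, put $\langle e\rangle:=\int_0^{2\pi}\int_{r_1}^{r_2}e_2W^{-1/2}\,dr\,d\phi$.

\begin{Lem}\label{lem:cohom}
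If $e\in\cC^4(\cA)$ is $\Gamma$-invariant and $\langle e\rangle=0$, then $\cK Y=e$ has a $\Gamma$-equivariant solution on $\cA$, linear in $e$, with $\|Y\|_{\cC^s(\cA)}\lesssim\|e\|_{\cC^{s+4}(\cA)}$.
\end{Lem}
\begin{proof}
We expand in $e^{in\phi}$ and use the same letters for the $n$-th coefficients. The equations are
\begin{equation}\label{eq:ab}
b'=inWa-\frac{e_1}2,\qquad(\sqrt Wa)'=in\sqrt Wb-\frac{e_2}{2\sqrt W}.
\end{equation}
The functions $\sigma_\pm:=b\pm\sqrt Wa$ satisfy
$$\sigma_\pm'=\pm in\sqrt W\sigma_\pm-\tfrac12\big(e_1\pm e_2W^{-1/2}\big),$$
and we require $\sigma_+=\sigma_-$ at both endpoints. Let $\sigma_0$ be the common value at $r_1$. Since $W^{-1/2}$ is integrable, the condition at $r_2$ has the form
$$2i\sin(\pi n\alpha)\,\sigma_0=O(\|e\|_{\cC^0}),$$
where the right-hand side is a linear functional of $e$. For $n=0$ this functional vanishes because $\langle e\rangle=0$, and we take $\sigma_0=0$. For $n\ne0$ we have $|\sin(\pi n\alpha)|\gtrsim1/|n|$, since $\alpha$ is a quadratic irrational. Thus $\|b\|_{\cC^0}\lesssim(1+|n|)\|e\|_{\cC^0}$.

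We now work on the left half of $[r_1,r_2]$; the right half is treated in the same way. Put $Gf:=W^{-1/2}\int_{r_1}^rW^{-1/2}f$. As $\sqrt Wa$ vanishes at $r_1$, \eqref{eq:ab} gives
$$a=in\,G(Wb)-\tfrac12Ge_2.$$
The zero of $W$ is simple. The substitution $r_1+\tau(r-r_1)$, $\tau\in[0,1]$, in the integral therefore shows that $G$ and $f\mapsto W^{-1}G(Wf)$ are bounded in every $\cC^j$. Since $(G(Wf))'=f-\frac12W'W^{-1}G(Wf)$, the map $f\mapsto G(Wf)$ is bounded from $\cC^j$ to $\cC^{j+1}$. Consequently
$$\|(a,b)\|_{\cC^0}\lesssim(1+|n|)^2\|e\|_{\cC^0},\qquad\|(a,b)\|_{\cC^{j+1}}\lesssim|n|\,\|(a,b)\|_{\cC^j}+\|e\|_{\cC^{j+1}}.$$
By induction, $\|(a,b)\|_{\cC^j}\lesssim\sum_{i\le j}(1+|n|)^{j-i+2}\|e\|_{\cC^i}$. Summation over $n$ gives the estimate. Finally, we average $Y$ over $\Gamma$.
\end{proof}

Next we study $L:=\partial_v\cF(w)$. Because of the factor $\det(D\Phi)$, this is a real symmetric differential operator of second order in $L^2(\R^2)^4$. It equals $L_0$ at the base point. We say that an operator $R$ depending on $(w,\delta)$ is $\cO(d)$ if
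\begin{equation}\label{eq:tame}
\|Rh\|_s\lesssim[w]_m\|h\|_{s+d}+[w]_{s+m}\|h\|_d.
\end{equation}
For example, $L-L_0=\cO(2)$. Products of such operators, with each other or with $L_0$, are of the same type with the orders added, once $m$ is increased.

Let $\Op$ denote the Weyl quantization. We multiply its kernel by a fixed radial cutoff in $x-x'$ that equals $1$ near $0$. This changes only smoothing terms, and it gives a compactly supported kernel to every symbol with compact support in $x$. For matrix symbols $a,b$ of orders $d,d'$, we use the following facts \cite[Sections 18.5--18.6]{Hormander}. The operator $\Op(a)$ has order $d$, its adjoint is $\Op(\bar a^T)$, and
\begin{equation}\label{eq:weyl}
\Op(a)\Op(b)-\Op\Big(ab+\frac1{2i}\{a,b\}\Big)\quad\text{has order }d+d'-2.
\end{equation}
The norms of these operators between fixed Sobolev spaces are bounded by finitely many seminorms of the symbols. The same holds for the remainder in a product of three operators.

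These facts have a tame version. Call a symbol of order $d$ {\em small} if it is supported in a fixed compact set in $x$ and
$$|\partial_x^\nu\partial_\xi^{\nu'}a|\lesssim[w]_{|\nu|+m}(1+|\xi|)^{d-|\nu'|}$$
for the fixed, finite set of $\nu'$ that the above bounds require. The operators in question are multilinear in the symbols and covariant under translations. So the Leibniz rule distributes $s$ derivatives among the symbols and the function, and interpolation moves all of them onto a single factor. It follows that an operator or a remainder of order $d\ge0$ is $\cO(d)$ whenever one of its symbols is small and each of the others is either small or fixed.

\begin{Lem}\label{lem:inverse}
Let $S\ge m$ and let $[w]_m$ be sufficiently small. There are real operators $Z$ and $\cI$, acting on symmetric functions, such that
$$(L-Z)\cI f=f,\qquad\|Zh\|_0\lesssim\|e(w)\|_{\cC^m(\cA)}\|h\|_2,$$
and $\cI-L_0^{-1}$ satisfies \eqref{eq:tame} with $d=0$ for $0\le s\le2S$.
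\end{Lem}
\begin{proof}
{\em Step 1: the principal symbol.} Let $x\in\supp\chi_1$ and $\xi\ne0$. Write the principal symbol of $L$ as
$$\ell=\begin{pmatrix}\ell_{11}&b^T\\b&\ell'\end{pmatrix}.$$
The $3\times3$ block $\ell'$ is close to $\ell'_0$, so it is invertible by \eqref{eq:ell0} and (Q2). By Lemma \ref{lem:det},
$$\ell_{11}-b^T(\ell')^{-1}b=\frac{\det\ell}{\det\ell'}=\mu\,(p_0+e),$$
where $\mu$ is smooth, even and homogeneous of degree $0$ in $\xi$, and equals $1$ at the base point.

Let $\wt e$ be the extension of $e|_\cA$. The form $e-\wt e$ vanishes on $\cA$, and hence to infinite order on $\partial\cA$. For $x\notin\cA$ and $|\xi|=1$, condition (Q3) gives $p_0\gtrsim\dist(x,\cA)$. So the derivatives of $1/p_0$ of order $j$ are $O(\dist(x,\cA)^{-1-j})$. By Taylor's formula at $\partial\cA$, the quotient $(e-\wt e)/p_0$, defined as zero over $\cA$, is smooth, and on $|\xi|=1$,
$$\Big|\partial_x^\nu\partial_\xi^{\nu'}\frac{e-\wt e}{p_0}\Big|\lesssim\|e-\wt e\|_{\cC^{|\nu|+|\nu'|+1}}.$$
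Put
$$z:=\diag(\mu\wt e,0,0,0),\qquad\mu_1:=\mu\Big(1+\frac{e-\wt e}{p_0}\Big),\qquad\tau:=\big((\ell')^{-1}\ell_0'\big)^{1/2},$$
where the square root is given by its power series at $I$. Then $\tau^T\ell'\tau=\ell'\tau^2=\ell_0'$. The Schur complement of $\ell'$ in $\ell-z$ is $\mu_1p_0$. Therefore
\begin{equation}\label{eq:congruence}
t^T(\ell-z)t=\ell_0,\qquad\text{where }t:=\begin{pmatrix}1&0\\-(\ell')^{-1}b&I\end{pmatrix}\begin{pmatrix}\mu_1^{-1/2}&0\\0&\tau\end{pmatrix}.
\end{equation}
Let $\chi_*(x,\xi)$ be the product of $\chi_1(x)$ and a radial function of $\xi$ that vanishes near $0$ and equals $1$ for $|\xi|\ge1$. By Moser's estimates, the symbols $\chi_*(t-I)$ and $\chi_*z$ are small. The operator $Z:=\Op(\chi_*z)$ is symmetric and satisfies the required bound.

{\em Step 2: the subprincipal symbol.} Up to terms of order $0$, the Weyl symbols of $L$ and $L_0$ are $\ell+i\ell_1$ and $\ell_0+i\ell_{01}$. Here $\ell_1$ and $\ell_{01}$ are real, antisymmetric and linear in $\xi$. For a real symbol $t_1$ homogeneous of degree $-1$, set
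$$T:=I+\Op\big(\chi_*(t-I+i\,tt_1)\big).$$
By \eqref{eq:weyl} and \eqref{eq:congruence}, in the interior of $\{\chi_*=1\}$ the symbol of $T^*(L-Z)T$ is
$$\ell_0+i\big(\ell_*+\ell_0t_1-t_1^T\ell_0\big)$$
up to order $0$, where
$$\ell_*:=t^T\ell_1t-\tfrac12\{t^T,\ell-z\}t-\tfrac12\{t^T(\ell-z),t\}.$$
The matrix $\ell_*$ is real. It is antisymmetric, because $T^*(L-Z)T$ is a symmetric operator and so has a Hermitian symbol. Hence
$$\ell_{01}-\ell_*=\begin{pmatrix}0&-b_*^T\\b_*&\ell_*'\end{pmatrix},\qquad(\ell_*')^T=-\ell_*'.$$
The zero in the corner is essential, since it allows us to remove this difference without dividing by $p_0$. Indeed, the choice
$$t_1:=\begin{pmatrix}0&0\\(\ell_0')^{-1}b_*&\frac12(\ell_0')^{-1}\ell_*'\end{pmatrix}$$
gives $\ell_*+\ell_0t_1-t_1^T\ell_0=\ell_{01}$, and $\chi_*t_1$ is small.

The symbols $z$ and $t$ are even in $\xi$ and $t_1$ is odd, so $Z$ and $T$ are real. The involutions in \eqref{eq:symm} act on symbols by a reflection of $(x,\xi)$ and conjugation with a diagonal sign matrix. Each operation above commutes with this action. Thus $Z$, $T$ and $T^*$ preserve symmetry.

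{\em Step 3: inversion.} Put $\cV:=T^*(L-Z)T-L_0$. When we expand $T=I+(T-I)$ and $L=L_0+(L-L_0)$, every term of $\cV$ contains a small factor. In the terms that involve $T-I$ or $\chi_0$, the coefficients of $L$ and $L_0$ may be cut off outside a compact set. Hence $\cV=\cO(2)$. By Steps 1 and 2, its symbols of orders $2$ and $1$ vanish for $x$ near $\supp\chi_0$ and $|\xi|\ge1$. The tame form of \eqref{eq:weyl} therefore gives $\cV\chi_0=\cO(0)$. By Lemma \ref{lem:L0},
$$R:=\cV L_0^{-1}=\cV\chi_0L_0^{-1}+\cV(1-\chi_0)L_0^{-1}=\cO(0).$$
If $[w]_m$ is small enough, depending on $S$, then for $s\le2S$ and $j\ge1$,
$$\|R^jf\|_s\lesssim j2^{-j}\big([w]_m\|f\|_s+[w]_{s+m}\|f\|_0\big).$$
So the Neumann series for $(I+R)^{-1}$ converges, and
$$\cI:=TL_0^{-1}(I+R)^{-1}T^*$$
satisfies the stated estimate. Moreover $T^*(L-Z)\cI=T^*$, and $T^*$ is injective because it is close to $I$. This completes the proof.
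\end{proof}

\begin{Lem}\label{lem:newton}
Let $S\ge m$ and let $[w]_m$ be sufficiently small. There is an increment $\dot w$, with $\dot v$ symmetric and $\dot X$ equivariant and supported in $\supp\chi_0$, such that
$$\|\dot w\|_S\lesssim[w]_{S+m},\qquad\|\dot w\|_0\lesssim\|\cR(w)\|_m,\qquad\|\cR(w)+\cR'(w)\dot w\|_0\lesssim\|\cR(w)\|_m^2.$$
\end{Lem}
\begin{proof}
We look for $\dot w$ in the form
$$\dot w=\big(h+Y\cdot\nabla(\bar u+v),\;D\Phi\,Y,\;\dot\lambda\big).$$
The part involving $Y$ is the derivative at $\tau=0$ of the change $\Phi\mapsto\Phi\circ(\mathrm{id}+\tau Y)$ with $u$ fixed. Under this change, $\cF$ varies by $(\dive Y)\cF+Y\cdot\nabla\cF$ and $\pi$ varies by $\{Y\cdot\xi,\pi\}$. Hence
\begin{equation}\label{eq:goodunknown}
\begin{aligned}
\cF'(w)\dot w&=Lh+\dot\lambda\,\partial_\lambda\cF+(\dive Y)\cF+Y\cdot\nabla\cF,\\
e'(w)\dot w&=e'(w)(h,0,\dot\lambda)+\cK Y+O\big(\|Y\|_{\cC^1(\cA)}\|e\|_{\cC^1(\cA)}\big)\quad\text{on }\cA.
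\end{aligned}
\end{equation}
Take $h:=h_0+\dot\lambda h_1$, where $h_0:=-\cI\cF$ and $h_1:=-\cI\partial_\lambda\cF$.

At the base point we have $h_1=(0,-\partial_\lambda Q,0,0)$, by differentiation of \eqref{eq:main} along the branch of profiles. Along this branch, $e=(W_{\lambda_0}-W_\lambda)\zeta^2$. By \eqref{eq:dalpha}, \eqref{eq:tame} and Lemma \ref{lem:inverse},
$$\big\langle e'(w)(h_1,0,1)\big\rangle=-4\pi^2\partial_\lambda\alpha+O([w]_m).$$
This is bounded away from zero by (Q4). We can therefore choose $\dot\lambda$, with $|\dot\lambda|\lesssim\|\cR(w)\|_m$, so that
$$\big\langle e(w)+e'(w)(h,0,\dot\lambda)\big\rangle=0.$$
Using Lemma \ref{lem:cohom}, we solve $\cK Y=-e(w)-e'(w)(h,0,\dot\lambda)$ on $\cA$, and we extend $Y$ to the plane.

For $s\le2S$, Lemmas \ref{lem:L0} and \ref{lem:inverse} give
$$\|h_0\|_s\lesssim\|\cF\|_s+[w]_{s+m}\|\cF\|_0,\qquad\|h_1\|_s\lesssim1+[w]_{s+m}.$$
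After increasing $m$, we obtain for $s\le S$
$$\|h\|_s+\|Y\|_{\cC^s}+\|\dot w\|_s\lesssim\|\cR(w)\|_{s+m}+[w]_{s+m}\|\cR(w)\|_m.$$
Together with \eqref{eq:taylor}, and with $m$ increased once more, this proves the first two inequalities. It also gives $\|h\|_2+\|Y\|_{\cC^1}\lesssim\|\cR(w)\|_m$. By \eqref{eq:goodunknown}, the two components of $\cR(w)+\cR'(w)\dot w$ are
$$Zh+(\dive Y)\cF+Y\cdot\nabla\cF\qquad\text{and}\qquad O\big(\|Y\|_{\cC^1(\cA)}\|e\|_{\cC^1(\cA)}\big).$$
Both are $O(\|\cR(w)\|_m^2)$, which is the third inequality.
\end{proof}

\section{Exact beams}\label{sec:beams}

\begin{altproof}{Theorem \ref{th:main}}
The set $\cG_0$ is open and dense by Theorem \ref{th:generic}. Let $g\in\cG_0$ and $l\ge4$. Fix $m\ge l+3$ so large that \eqref{eq:taylor} and Lemma \ref{lem:newton} hold, and put $S:=8m^2$.

We let $\Pi_N$ act on increments by $\Pi_N\dot w:=(\Pi_N\dot v,\chi_1\Pi_N\dot X,\dot\lambda)$. Since $\chi_1\dot X=\dot X$, the estimates \eqref{eq:smoothing} remain valid. For a large $N_0$, define
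$$N_{j+1}:=N_j^{3/2},\qquad w_0:=\bar w,\qquad w_{j+1}:=w_j+\Pi_{N_j}\dot w_j,$$
where $\dot w_j$ is given by Lemma \ref{lem:newton} at $w_j$. We claim that $[w_j]_m$ stays small and that
\begin{equation}\label{eq:induction}
[w_j]_{S+m}\le N_j^{3m},\qquad\|\cR(w_j)\|_0\le N_j^{-5m}.
\end{equation}
We have $[w_0]_s=\delta$ and $\|\cR(w_0)\|_0\le C\delta$. So \eqref{eq:induction} holds for $j=0$ with $N_0:=(C\delta)^{-1/(5m)}$, which is large when $\delta$ is small.

Assume the claim up to $j$ and write $N=N_j$. By \eqref{eq:taylor} and Lemma \ref{lem:newton}, we have $\|\cR(w_j)\|_S+\|\dot w_j\|_S\lesssim N^{3m}$. Interpolation gives
$$\|\cR(w_j)\|_m\lesssim N^{-5m(1-m/S)+3m^2/S}=N^{1-5m}.$$
Hence
$$\|\Pi_N\dot w_j\|_m\lesssim N^{1-4m},\qquad\|\Pi_N\dot w_j\|_{S+m}\lesssim N^{4m},\qquad\|\dot w_j-\Pi_N\dot w_j\|_m\lesssim N^{4m-S}.$$
The first bound, summed over the previous steps, gives
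\begin{equation}\label{eq:small}
[w_{j+1}]_m\lesssim\delta+N_0^{1-4m}.
\end{equation}
The second gives $[w_{j+1}]_{S+m}\le N^{9m/2}$. Finally, by \eqref{eq:taylor} and Lemma \ref{lem:newton},
$$\|\cR(w_{j+1})\|_0\lesssim\|\cR(w_j)\|_m^2+\|\dot w_j-\Pi_N\dot w_j\|_m+\|\Pi_N\dot w_j\|_m^2\lesssim N^{2-8m}.$$
Since $m>4$, this is at most $N^{-15m/2}$ when $N_0$ is large. The claim follows.

Thus $(w_j)$ converges in the norm $\|\cdot\|_m$ to some $w=(v,X,\lambda_\eps)$ with $\cF(w)=0$. By \eqref{eq:small}, $[w]_m\to0$ as $\eps\to0$. The map $\Phi=\mathrm{id}+X$ is a $\Gamma$-equivariant diffeomorphism of class $\cC^{m-2}$. Hence $u=(\bar u+v)\circ\Phi^{-1}$ is symmetric, solves $F(u,\lambda_\eps)=0$, and tends to $\bar u$ in $\cH^{m-2}\subset\cH^{l+1}$.

Define $U$ by \eqref{eq:helical}. By Lemma \ref{lem:maxwell}, it yields an exponentially localized solution to \eqref{eq:maxwell}--\eqref{eq:law}. Its electric profile $E_\eps=\cE U$ converges in $H^l$ to $Q(|y|)R_\theta(1,0,0)$. In particular, it is nontrivial for small $\eps$. A dilation of $(x,z,t)$ gives every wave number $k$.
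\end{altproof}

\begin{altproof}{Corollary \ref{cor:kerr}}
By Theorem \ref{th:generic}, there is $g\in\cG_0$ such that $g(s)-s$ has compact support in $(0,\infty)$ and $|g'-1|\le\eta$. For small $\eps$, the function $f(s):=\eps g(s/\eps)$ has the required properties. If $(E,B)$ is a beam from Theorem \ref{th:main}, then $\sqrt\eps\,(E,B)$ is a beam for the law $D=(1+f(|E|^2))E$.
\end{altproof}

\begin{Rem}\label{rem:kerr}
For $g(s)=s$, equation \eqref{eq:nls} is invariant under scaling. Then $\alpha$ does not depend on $\lambda$, and {\rm(Q4)} fails. The rotation number can change only through terms of order $\eps$, and these are as large as the terms that break the rotational symmetry. Our argument does not cover this degenerate case. We have also not verified {\rm(Q4)--(Q6)} for any law given by an explicit formula, although $\cG_0$, being open and dense, contains polynomials arbitrarily close to any element of $\cG$.
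\end{Rem}

\begin{thebibliography}{99}

\bibitem{Alinhac} S. Alinhac: {\em Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations {\bf 14} (1989), 173--230.

\bibitem{Bambusi} D. Bambusi: {\em Lyapunov center theorem for some nonlinear PDE's: a simple proof}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 29} (2000), 823--837.

\bibitem{BIR} G. Bruell, P. Idzik, W. Reichel: {\em Traveling waves for a quasilinear wave equation}, arXiv:2204.05570.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai: {\em Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. {\bf 39} (2007), 1070--1111.

\bibitem{CGT} R. Y. Chiao, E. Garmire, C. H. Townes: {\em Self-trapping of optical beams}, Phys. Rev. Lett. {\bf 13} (1964), 479--482.

\bibitem{CdV} Y. Colin de Verdi\`ere: {\em Bohr--Sommerfeld rules to all orders}, Ann. Henri Poincar\'e {\bf 6} (2005), 925--936.

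\bibitem{Hamilton} R. S. Hamilton: {\em The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. {\bf 7} (1982), 65--222.

\bibitem{HR} B. Helffer, D. Robert: {\em Puits de potentiel g\'en\'eralis\'es et asymptotique semi-classique}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 41} (1984), 291--331.

\bibitem{Hormander} L. H\"ormander: {\em The Analysis of Linear Partial Differential Operators III}, Springer, Berlin, 1985.

\bibitem{ILR} A. Ifa, H. Louati, M. Rouleux: {\em Bohr--Sommerfeld quantization rules revisited: the method of positive commutators}, arXiv:1702.06758.

\bibitem{IP} G. Iooss, P. I. Plotnikov: {\em Small divisor problem in the theory of three-dimensional water gravity waves}, Mem. Amer. Math. Soc. {\bf 200} (2009), no. 940.

\bibitem{KM} S. Klainerman, A. Majda: {\em Formation of singularities for wave equations including the nonlinear vibrating string}, Comm. Pure Appl. Math. {\bf 33} (1980), 241--263.

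\bibitem{KR} S. Kohler, W. Reichel: {\em Breather solutions for a quasi-linear $(1+1)$-dimensional wave equation}, Stud. Appl. Math. {\bf 148} (2022), 689--714.

\bibitem{KF} S. Kurkowski, K. A. Forbes: {\em Orbital angular momentum control of third-harmonic generation and vortex dichroism in isotropic media}, arXiv:2603.26238.

\bibitem{Kwong} M. K. Kwong: {\em Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. {\bf 105} (1989), 243--266.

\bibitem{MST} J. B. McLeod, C. A. Stuart, W. C. Troy: {\em An exact reduction of Maxwell's equations}, in: Nonlinear Diffusion Equations and Their Equilibrium States 3, Birkh\"auser, Boston, 1992, 391--405.

\bibitem{MR} J. Mederski, W. Reichel: {\em Travelling waves for Maxwell's equations in nonlinear and nonsymmetric media}, arXiv:2112.15146.

\bibitem{MS} J. Mederski, J. Schino: {\em Travelling waves for Maxwell's equations in nonlinear and symmetric media}, arXiv:2406.01433.

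\bibitem{Ohrem} S. Ohrem: {\em Breather solutions to nonlinear Maxwell equations with retarded material laws}, arXiv:2508.20938.

\bibitem{OR1} S. Ohrem, W. Reichel: {\em Existence of traveling breather solutions to cubic nonlinear Maxwell equations in waveguide geometries}, arXiv:2407.18729.

\bibitem{OR2} S. Ohrem, W. Reichel: {\em Travelling breather solutions in waveguides for cubic nonlinear Maxwell equations with retarded material laws}, arXiv:2503.11539.

\bibitem{PT} P. I. Plotnikov, J. F. Toland: {\em Nash--Moser theory for standing water waves}, Arch. Ration. Mech. Anal. {\bf 159} (2001), 1--83.

\bibitem{Seeley} R. T. Seeley: {\em Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. {\bf 15} (1964), 625--626.

\bibitem{Stuart} C. A. Stuart: {\em Self-trapping of an electromagnetic field and bifurcation from the essential spectrum}, Arch. Rational Mech. Anal. {\bf 113} (1991), 65--96.

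\bibitem{SZ} C. A. Stuart, H.-S. Zhou: {\em Existence of guided cylindrical TM-modes in a homogeneous self-focusing dielectric}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 18} (2001), 69--96.

\bibitem{Zehnder} E. Zehnder: {\em Generalized implicit function theorems with applications to some small divisor problems, I}, Comm. Pure Appl. Math. {\bf 28} (1975), 91--140.

\end{thebibliography}

\end{document}
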